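\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bN}{\mathbf N}
\newcommand{\bL}{\mathbf L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\title{SHARP EFFECTIVE RATIONAL APPROXIMATION ON FLAG VARIETIES}
\author{Claude}
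\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the size and the limit distribution of the fluctuations of the number of rational approximants, at the critical exponent, on every flag variety over $\Q$. Both are governed by an explicit index $p$. The optimal error exponent is $\max(1/2,1/p)$, and the limit law is Gaussian for $p\geq2$ and $p$-stable for $p<2$. Schmidt's exponent $1/2$ holds on all quadrics except the split surface. For $k$-planes in $\R^n$, $2\le k\le n-2$, the correct exponent is $\max(k,n-k)/n$. We use homogeneous dynamics and an asymptotic formula for the tail of the Siegel transform.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

\paragraph{\textbf{Counting rational approximants}}
Fix $c>0$. By a theorem of Schmidt \cite{Sch60}, for almost every $x\in\R^m$ the inequality $\|x-\mathbf a/q\|<cq^{-1-1/m}$ has
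\begin{equation}\label{schmidt}
C_{c,m}T+O_{x,\eps}(T^{1/2+\eps})
\end{equation}
solutions with $1\le q<e^T$. Central limit theorems for this count were proved in \cite{DFV17,BG19}.

The intrinsic problem on the sphere $\mathrm S^n$ was studied by Kleinbock and Merrill \cite{KM15}. Alam and Ghosh \cite{AG22} found the main term of the counting function. Ouaggag obtained a power saving \cite{Oua23} and later, for $n\geq3$, an error of square-root order and a central limit theorem \cite{Oua24}. Kelmer and Yu \cite{KY23,KY26} proved power savings on ellipsoids for general approximating functions.

Projective spaces and spheres are flag varieties, as are quadrics \cite{FKMS22} and Grassmannians \cite{Sch67}. De Saxc\'e \cite{dS20} developed Diophantine approximation on all of these at once. We ask what becomes of \eqref{schmidt} and of the central limit theorem in this generality.

Let $\bG$ be a connected, simply connected semisimple $\Q$-group and $\bP$ a proper parabolic $\Q$-subgroup. Without loss of generality, $\bP$ contains no $\Q$-simple factor of $\bG$. Italic letters denote real points. Fix a $\Q$-representation $V$ and a rational vector $v_0$ whose line $x_0$ has stabilizer $\bP$, so that $X=G/P\subset\mathbb P(V)$. Fix also a maximal compact subgroup $K\subset G$, a $K$-invariant Euclidean norm on $V$, and a lattice $V(\Z)\subset V(\Q)$. The height $H(v)$ of $v\in X(\Q)$ is the norm of a primitive vector on the line $v$.

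Choose a minimal parabolic $\Q$-subgroup $\bP_0\subset\bP$ and a maximal $\Q$-split torus in $\bP_0$. Let $\fa$ be the real Lie algebra of the torus and $\fa^+$ the closed positive chamber. We write $m_\gamma$ for the multiplicity of a root $\gamma$, $\rho=\frac12\sum_{\gamma>0}m_\gamma\gamma$, and $\chi\in\fa^*$ for the weight of $v_0$. Let $Y\in\fa$ be the element on which the simple roots of the Levi subgroup of $\bP$ vanish and the other simple roots equal $1$.

The $(-1)$-eigenspace of $\operatorname{ad}Y$ defines a $G$-invariant distribution on $X$. A $K$-invariant Euclidean structure on this distribution defines a Carnot--Carath\'eodory distance, denoted $\dist$. It is Riemannian when the unipotent radical of $\bP$ is abelian, as for quadrics and Grassmannians. The almost sure Diophantine exponent of $X$ is $\beta=1/\chi(Y)$ \cite{dS20}, and we study
$$
N_{T,c}(x)\coloneqq\bigl|\{v\in X(\Q): H(v)<e^T,\ \dist(x,v)<cH(v)^{-\beta}\}\bigr|.
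$$
The following estimate is due to Pfitscher, who had earlier found the main term \cite{Pfi24}.

\begin{thm}[\cite{Pfi25}]
Suppose that $\bG$ is almost $\Q$-simple and that $\bP$ is maximal with abelian unipotent radical. There are $\varkappa>0$ and $\delta>0$ such that $N_{T,c}(x)=\varkappa T+O_x(T^{1-\delta})$ for almost every $x\in X$.
\end{thm}

On Grassmannians, Pfitscher and Yu \cite{PY26} extended this to all non-increasing approximating functions and to subspaces of different dimensions, again with an unspecified power saving. We consider only the critical exponent. There we find the optimal error exponent and the limit law, for every parabolic subgroup and every height as above.\\

\paragraph{\textbf{The index of a flag variety}}
Let $W$ be the relative Weyl group, $W_P$ the stabilizer of $\chi$, and $W^P$ the set of shortest representatives of $W/W_P$. For $w\in W^P\setminus\{1\}$ put
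\begin{equation}\label{sw}
s_w\coloneqq\max\left\{\frac{\langle\rho,\gamma^\vee\rangle+m_\gamma+2m_{2\gamma}}{\langle\chi,\gamma^\vee\rangle}:\ \gamma>0\text{ indivisible},\ w\gamma<0\right\},
\end{equation}
and let $\nu_w+1$ be the number of roots attaining the maximum. Put $s_1=\nu_1=0$. We define
$$
\ell_w\coloneqq\rho-w\rho+s_w\,w\chi,\qquad \fa_w^+\coloneqq\{y\in\fa^+:w\chi(y)\geq0\},
$$
and the \emph{index} $p\in(0,\infty]$ by
\begin{equation}\label{index}
\frac1p\coloneqq\max\left\{\frac{\ell_w(y)}{2\rho(y)}:\ w\in W^P,\ y\in\fa_w^+\setminus\{0\}\right\}.
\end{equation}
If $p<\infty$, let $\mathfrak f_w$ be the face of $\fa_w^+$ on which $p\ell_w=2\rho$, and put
$$
\nu\coloneqq\max_{w:\,\mathfrak f_w\neq0}\bigl(\dim\mathfrak f_w-1+p\nu'_w\bigr),
$$
where $\nu'_w=0$ if $w\chi$ vanishes on $\mathfrak f_w$, and $\nu_w'=\nu_w$ otherwise. Finally, let
$$
B_T\coloneqq\begin{cases}T^{1/2}&\text{if }p>2,\\ \bigl(T(\log T)^{\nu+1}\bigr)^{1/2}&\text{if }p=2,\\ \bigl(T(\log T)^{\nu}\bigr)^{1/p}&\text{if }p<2.\end{cases}
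$$
In the statements below, convergence in distribution refers to an arbitrary absolutely continuous probability measure on $X$. The limit does not depend on this measure.

\begin{thm}\label{main}
We have $p>1$ if and only if $\bP$ is maximal. There is a constant $\varkappa$, positive if $p>1$ and zero otherwise, such that the following holds for every $\eps>0$.
\begin{enumerate}
\item[(a)] If $p\geq2$, then for almost every $x\in X$,
$$
N_{T,c}(x)=\varkappa T+O_{x,\eps}\bigl(B_T(\log T)^{3/2+\eps}\bigr),\qquad \limsup_{T\to\infty}\frac{N_{T,c}(x)-\varkappa T}{B_T}=\infty.
$$
Moreover, $(N_{T,c}-\varkappa T)/B_T$ converges in distribution to a centered normal law of positive variance.
\item[(b)] If $p<2$, then for almost every $x\in X$,
$$
N_{T,c}(x)=\varkappa T+O_{x,\eps}\bigl(B_T(\log T)^{1/p+\eps}\bigr),\qquad \limsup_{T\to\infty}\frac{|N_{T,c}(x)-\varkappa T|}{B_T(\log T)^{1/p}}=\infty.
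$$
Moreover, $(N_{T,c}-A_T)/B_T$ converges in distribution to a non-degenerate $p$-stable law, totally skewed to the right. Here $A_T=\varkappa T$ if $p\neq1$. If $p=1$, then $A_T$ is a suitable centering, asymptotic to a positive multiple of $T(\log T)^{\nu+1}$.
\item[(c)] If $\bP$ is not maximal, there is no function $a(T)$ such that $N_{T,c}(x)\sim a(T)$ on a set of positive measure.
\end{enumerate}
\end{thm}

We make this explicit in the two classical families.

\begin{thm}\label{quadrics}
Let $X$ be a smooth projective quadric of dimension $n\geq1$, defined by a rational form of Witt index $r\geq1$ over $\Q$. If $r=1$, then $p=\infty$. If $r\geq2$, then $p=n+1-r$ and $\nu=0$.

In particular, $N_{T,c}(x)=\varkappa T+O_{x,\eps}(T^{1/2+\eps})$ almost everywhere and a central limit theorem holds, unless $(n,r)=(2,2)$. The normalization is $\sqrt{T\log T}$ for $(n,r)=(3,2),(4,3)$, and $\sqrt T$ in the other cases.
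\end{thm}

Spheres have $r=1$. Note that we count each rational point once, while \cite{AG22,Oua23} also count non-reduced fractions.

\begin{thm}\label{grassmannians}
Let $2\le k\le n-2$ and $k\le d<n$. For a $d$-plane $x\subset\R^n$, let $N_{T,c}(x)$ count the rational $k$-planes $v$ with
$$
H(v)<e^T,\qquad \dist(x,v)<cH(v)^{-\frac n{k(n-d)}},
$$
where $H$ is the Pl\"ucker height and $\dist$ is the Euclidean norm of the vector of principal angles. Then the conclusions of Theorem \ref{main} hold with
$$
p=\frac n{\max(k,n-k)},\qquad\nu=0.
$$
\end{thm}

For planes in $\R^5$, for example, the fluctuations have order $T^{3/5}$ and follow a $\frac53$-stable law. The reason is that approximants come in clusters. A random lattice in $\R^n$ has a vector of length at most $\eps$ with probability about $\eps^n$, and a vector of length $\eps$ lies in about $\eps^{-(n-k)}$ primitive sublattices of rank $k$ and bounded covolume. Formula \eqref{index} compares all mechanisms of this kind.\\

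\paragraph{\textbf{Outline of the paper}}
Section \ref{correspondence} relates $N_{T,c}$ to an ergodic sum of a Siegel transform, by the tessellation used in \cite{AG22,Oua23,Pfi25}. The main new ingredient is Theorem \ref{tail}, which shows that Siegel transforms have tails asymptotic to a multiple of $M^{-p}(\log M)^\nu$. It refines the integrability results of \cite{Pfi25}. Its proof starts from the observation of Franke, Manin and Tschinkel \cite{FMT89} that height zeta functions of flag varieties are Eisenstein series.

In Section \ref{approximation} we truncate and smooth the Siegel transform, in the spirit of \cite{BG19,Oua23}. Our covariance bounds lose only a constant factor against the second moment. We also prove an equidistribution statement for whole trajectories issued from a $K$-orbit, which lets us work with the invariant measure. Section \ref{limit laws} proves the limit laws, Section \ref{estimate} the almost sure statements, and Section \ref{examples} computes the index in the two families.

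\section{Diophantine approximation on $X$ and dynamics on the space of lattices}\label{correspondence}

Let $\cC$ be the set of non-zero vectors on the lines of $X$, taken up to sign. It is a homogeneous space of $G$, and we fix a smooth positive measure on it. We identify $X(\Q)$ with the set $\Lambda_0\subset\cC$ of primitive vectors. Let $\Gamma$ be the stabilizer of $V(\Z)$ in $\bG(\Q)$, and $\mu$ the invariant probability measure on $\cX=G/\Gamma$. The symbols $\E$, $\Var$, $\Cov$ refer to $\mu$. The Siegel transform of a function $f$ on $\cC$ is
$$
\hat f(g\Gamma)\coloneqq\sum_{v\in\Lambda_0}f(gv).
$$
Implied constants may depend on the data fixed so far, including $c$.

Put $a_t=\exp(-t\beta Y)$. This flow is unbounded in every simple factor of $G$. It expands the unipotent group $U$ opposite to $P$. The Lie algebra of $U$ is generated by the $(-1)$-eigenspace of $\operatorname{ad}Y$. The Euclidean structure at $x_0$ thus gives a left-invariant Carnot--Carath\'eodory distance on $U$, and we write $|u|$ for the distance from $u$ to $1$. On the open set $\cC^\circ=\{s\,uv_0:s>0,\ u\in U\}$ we define
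$$
h(s\,uv_0)\coloneqq s\|v_0\|,\qquad r(s\,uv_0)\coloneqq|u|.
$$

\begin{lem}\label{coordinates}
\begin{enumerate}
\item[(i)] $h(a_tz)=e^{-t}h(z)$ and $r(a_tz)=e^{\beta t}r(z)$.
\item[(ii)] The map $(h,r):\cC^\circ\to(0,\infty)\times[0,\infty)$ is proper and locally H\"older. It sends some smooth positive measure to $r^{d_0-1}dh\,dr$, where $d_0\geq1$.
\item[(iii)] If $r(z)$ or $\dist(x_0,\R z)$ is small enough, then $z\in\cC^\circ$ and
$$
\dist(x_0,\R z)=r(z)\bigl(1+O(r(z))\bigr),\qquad\|z\|=h(z)\bigl(1+O(r(z))\bigr).
$$
\end{enumerate}
\end{lem}

\begin{proof}
We have $a_tv_0=e^{-t}v_0$, and conjugation by $a_t$ is the dilation of $U$ of ratio $e^{\beta t}$. This gives (i). It also gives (ii), for the measure $dh\,du$ suitably normalized, since $|\cdot|$ is proper and locally H\"older.

In the chart $u\mapsto ux_0$, both distances come from the same distribution. The two Euclidean structures on it are smooth and agree at $1$. Their ratio is therefore $1+O(r)$ along any horizontal path of length $O(r)$ issued from $1$. This proves the first estimate in (iii). The second follows from $uv_0=v_0+O(|u|)$.
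\end{proof}

\paragraph{\textbf{Tessellation}}
For real $T>0$, let
$$
F_T\coloneqq\{z\in\cC^\circ:1\le h<e^T,\ rh^\beta<c\},\qquad S_T\coloneqq\hat{\mathbf 1}_{F_T},\qquad Z\coloneqq S_1.
$$
By (i), $S_{T+T'}=S_T+S_{T'}\circ a_T$. In particular $S_T=\sum_{t=0}^{T-1}Z\circ a_t$ for integers $T$. For small $\eps>0$ we use the following neighborhood of $\partial F_1$:
$$
D_\eps\coloneqq\{-\eps\le\log h\le1+\eps,\ rh^\beta\le c+\eps\}\setminus\{\eps<\log h<1-\eps,\ rh^\beta<c-\eps\}.
$$
By (ii), it is compact and has measure $O(\eps)$.

\begin{lem}\label{comparison}
Let $k\in K$. Suppose that $a_tk\Lambda_0$ meets $D_{e^{-\beta t/2}}$ for only finitely many large integers $t$. Then $N_{T,c}(k^{-1}x_0)=S_T(k\Gamma)+O_k(1)$ for all integers $T\geq1$.
\end{lem}

\begin{proof}
Let $v\in\Lambda_0$ have large height and be counted by exactly one of the two functions. Put $z=kv$, so that $H(v)=\|z\|$ and $\dist(k^{-1}x_0,v)=\dist(x_0,\R z)$. By Lemma \ref{coordinates}, $t=\lfloor\log h(z)\rfloor$ is large and $r(z)\ll e^{-\beta t}$.

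Part (iii) now gives $rh^\beta\le c+O(e^{-\beta t})$ at $z$. It also shows that either $rh^\beta=c+O(e^{-\beta t})$ or $\log h=T+O(e^{-\beta t})$. Hence $a_tz\in D_{e^{-\beta t/2}}$. So $v$ belongs to a finite set independent of $T$.
\end{proof}

\section{Distribution of the Siegel transform}

Fix a number $s_*$ larger than all the $s_w$. We take it so large that, for each $w$, the form $\rho-w\rho+s_*w\chi$ is negative on every edge of the cone $\{y\in\fa^+:w\chi(y)\le0\}$ on which $w\chi\neq0$. We control Siegel transforms by the function
$$
\alpha(g\Gamma)\coloneqq\sum_{v\in\Lambda_0}(1+\|gv\|)^{-s_*}.
$$
A similar majorant is used in \cite{PY26}. We show below that $\alpha$ is finite. Comparing term by term, $\log\alpha$ is then uniformly Lipschitz for the action of $G$, and $|\hat f|\ll_f\alpha$ for bounded $f$ of compact support. Put
$$
\Delta(M)\coloneqq M^{-p}(\log M)^\nu,
$$
with $\Delta=0$ if $p=\infty$. The letter $M$ always denotes a large number.

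\begin{thm}\label{tail}
If $p=\infty$, then $\alpha$ is bounded. If $p<\infty$, then $\mu(\alpha>M)\asymp\Delta(M)$, and for every Riemann integrable $f\geq0$ with compact support in $\cC$ the finite limit
$$
\mathfrak c(f)\coloneqq\lim_{M\to\infty}\frac{\mu(\hat f>M)}{\Delta(M)}
$$
exists. It is positive if $f$ has a positive lower bound on some non-empty open set.
\end{thm}

\subsection{Constant terms}
Let $K_f\subset\bG(\A_f)$ be the stabilizer of $V(\widehat\Z)$. By strong approximation, $\cX=K_f\backslash\bG(\A)/\bG(\Q)$. Let $\cK$ be a maximal compact subgroup of $\bG(\A)$ in good position \cite[I.1.4]{MW95}. Theorem \ref{tail} is unaffected by a change of norm on $V$, so in this section we take the norm to be $\cK_\infty$-invariant.

For $z\in\bG(\A)v_0$, let $\|z\|_f$ be the product over the finite places of the norms defined by $V(\Z)$, and put $[z]=\|z\|_fz_\infty\in\cC$. Multiplying $z$ by an idele multiplies $[z]$ by its absolute value. If $z$ is rational, then $[z]$ is primitive. Hence
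$$
\hat f(g)=\sum_{q\in\bG(\Q)/\bP(\Q)}f([gqv_0]),\qquad g\in\bG(\A).
$$

For a standard parabolic subgroup $\bQ=\bL\bN$, the constant term is
$$
\hat f_{\bQ}(g)=\int_{\bN(\A)/\bN(\Q)}\hat f(gn)\,dn.
$$
All unipotent quotients are given volume one. As usual, a superscript $1$ denotes the common kernel of the absolute values of all rational characters. Let $\bN_0$ be the unipotent radical of $\bP_0$. Choose rational representatives of the elements of $W^P$, and put $\bN_w=\bN_0\cap w\mathbf Uw^{-1}$. The roots of $\bN_w$ add up to $\rho-w\rho$. Unfolding along the Bruhat decomposition $X(\Q)=\bigsqcup_w\bN_w(\Q)wx_0$ gives, for $y\in\fa$,
\begin{equation}\label{constant term}
\hat f_{\bP_0}(g\exp(-y))=\sum_{w\in W^P}e^{(\rho-w\rho)(y)}I_w\bigl(f,g;e^{w\chi(y)}\bigr),
\end{equation}
where
$$
I_w(f,g;R)\coloneqq\int_{\bN_w(\A)}f\bigl(R^{-1}[gnwv_0]\bigr)\,dn.
$$
The component of weight $w\chi$ of $nwv_0$ is $wv_0$. Therefore
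\begin{equation}\label{height below}
\|[gnwv_0]\|\gg_g1\qquad\text{for }n\in\bN_w(\A).
\end{equation}

\begin{lem}\label{cells}
Let $w\neq1$ and $g\in\bG(\A)$. For $f\in C_c(\cC)$, the quotient of $I_w(f,g;R)$ by $R^{s_w}(\log R)^{\nu_w}$ has a finite limit as $R\to\infty$. For $f=\mathbf 1_{\{\|z\|\le1\}}$, it has a finite positive limit.
\end{lem}

\begin{proof}
We first recall some facts from the theory of Eisenstein series; see \cite{Lan76}, \cite[II.1.6, IV.1, IV.3]{MW95} and \cite[\S2]{FMT89}. For $\lambda\in\fa^*_{\mathbb C}$, consider the $\cK$-finite functions on $\bG(\A)$ with
$$
\phi(g\exp(-y)\omega)=e^{(\lambda+\rho)(y)}\phi(g),\qquad y\in\fa,\ \omega\in\bP_0(\A)^1.
$$
The intertwining integral $\phi\mapsto\int_{\bN_w(\A)}\phi(\cdot\,nw)\,dn$ on this space is a composition of rank one operators. There is one operator for each indivisible $\gamma>0$ with $w\gamma<0$, and it is a meromorphic function of $\zeta=\langle\lambda,\gamma^\vee\rangle$. Its defining integral converges absolutely for $\operatorname{Re}\zeta>m_\gamma+2m_{2\gamma}$. Its poles in $\operatorname{Re}\zeta>0$ are real and simple. On the $\cK$-invariant vector it acts by a scalar, which has a pole at $\zeta=m_\gamma+2m_{2\gamma}$.

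Let $\phi\geq0$ be a $\cK_\infty$-finite function on $X$. Then $\phi_s(g)=\phi(g_\infty x_0)\|[gv_0]\|^{-s}$ belongs to the above space with $\lambda=s\chi-\rho$. Its restriction to $\cK$ is entire in $s$ and stays in a finite-dimensional space. By \eqref{sw}, the integral
$$
\int_{\bN_w(\A)}\phi_s(gnw)\,dn
$$
converges for $\operatorname{Re}s>s_w$. It extends holomorphically across $\operatorname{Re}s=s_w$, except for a pole of order at most $\nu_w+1$ at $s_w$. For $\phi=1$ and real $s$, the function $\phi_s$ is comparable to the $\cK$-invariant vector, so the order is exactly $\nu_w+1$.

This integral is the Mellin--Stieltjes transform of the non-decreasing function $I_w(f,g;\cdot)$, where $f(z)=\phi(\R z)\mathbf 1_{\{\|z\|\le1\}}$. By Delange's Tauberian theorem \cite{Del54}, the required limit exists, and it is a positive multiple of the coefficient of $(s-s_w)^{-\nu_w-1}$. If that coefficient vanishes, apply the theorem to $\phi+1$ and $1$, and subtract.

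Finally, any $f\in C_c(\cC)$ is a uniform limit of linear combinations of dilates of such functions, supported in a fixed ball. The case $\phi=1$ bounds the error of this approximation.
\end{proof}

\subsection{Growth in the cusps}
For a fixed $y_0\in\fa$, let $\mathfrak S$ be the set of elements
\begin{equation}\label{siegel set}
g=k\exp(y_0-y)\omega,\qquad k\in\cK,\quad y=y(g)\in\fa^+,\quad\omega\in\bP_0(\A)^1.
\end{equation}
Let $\mult(g)$ be the number of $q\in\bG(\Q)/\bP_0(\Q)$ with $gq\in\mathfrak S$. Reduction theory \cite{God64,Bor69} gives the following for a suitable $y_0$.
\begin{enumerate}
\item[(R1)] $1\le\mult(g)\ll1$ on $\bG(\A)$.
\item[(R2)] If $g,gq\in\mathfrak S$ with $q\in\bG(\Q)$, and a simple root $\gamma$ is large enough at $y(g)$, then $q$ lies in the standard maximal parabolic subgroup attached to $\gamma$.
\end{enumerate}
We let $\omega$ range over a relatively compact fundamental domain for $\bP_0(\A)^1/\bP_0(\Q)$. With suitably normalized Haar measures,
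\begin{equation}\label{integration}
\int_\cX\varphi\,d\mu=\iiint\frac{\varphi(g)}{\mult(g)}\,e^{-2\rho(y)}\,dy\,d\omega\,dk.
\end{equation}
For $y\in\fa^+$ define
$$
b_w(y)\coloneqq\begin{cases}e^{\ell_w(y)}(1+w\chi(y))^{\nu_w}&\text{if }w\chi(y)\geq0,\\ e^{(\rho-w\rho+s_*w\chi)(y)}&\text{if }w\chi(y)\le0,\end{cases}\qquad b(y)\coloneqq\sum_{w\in W^P}b_w(y).
$$

\begin{lem}\label{growth}
For $g$ as in \eqref{siegel set} we have $\alpha(g)\asymp b(y)$. Moreover, there is a non-negative $f_0\in C_c^\infty(\cC)$ such that $\hat f_0(g)\gg b_w(y)$ whenever $w\neq1$ and $w\chi(y)\geq-1$.
\end{lem}

\begin{proof}
Let $n$ range over a relatively compact fundamental domain for $\bN_0(\A)/\bN_0(\Q)$. Since $y\in\fa^+$, we can write $g=g'\exp(-y)n$ with $g'$ in a fixed compact set. Hence $\|[gqv_0]\|\asymp\|[\exp(-y)nqv_0]\|$, uniformly in $q$. Averaging over $n$ gives $\alpha(g)\asymp\alpha_{\bP_0}(\exp(-y))$.

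Now apply \eqref{constant term} to $f=(1+\|z\|)^{-s_*}$. The term $w=1$ is $\asymp1$. For $w\neq1$, Lemma \ref{cells}, \eqref{height below} and partial summation give
$$
I_w(f,1;R)\asymp R^{s_w}(1+\log R)^{\nu_w}\quad(R\geq1),\qquad I_w(f,1;R)\asymp R^{s_*}\quad(R\le1).
$$
This proves the first claim.

Let $f_1$ be the indicator function of $\{C^{-1}\le\|z\|\le C\}$. If $C$ is large, then $I_w(f_1,1;R)\gg R^{s_w}(2+\log R)^{\nu_w}$ for $R\geq e^{-1}$, by Lemma \ref{cells} and $s_w>0$. If $f_0=1$ on a sufficiently large annulus, the comparison of norms above gives $\hat f_0(g)\geq(\hat f_1)_{\bP_0}(\exp(-y))$. The second claim follows.
\end{proof}

The next lemma upgrades this order of magnitude to an asymptotic along each ray.

\begin{lem}\label{rays}
Let $f\in C_c^\infty(\cC)$, $k\in\cK$, $g_1\in\bP_0(\A)\cap\mathfrak S$ and $\xi\in\fa^+\setminus\{0\}$. Put $g_\tau=k\exp(-\tau\xi)g_1$. Then $\hat f(g_\tau)/b(\tau\xi)$ and $\mult(g_\tau)$ have finite limits as $\tau\to\infty$.
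\end{lem}

\begin{proof}
Let $\bQ=\bL\bN$ be the standard parabolic subgroup whose Levi subgroup $\bL$ is the centralizer of $\xi$. By (R2), only elements $q\in\bQ(\Q)$ contribute to $\mult(g_\tau)$ for large $\tau$. For these, the Iwasawa coordinate of $g_\tau q$ is $y(g_1q)+\tau\xi$. So $\mult(g_\tau)$ is eventually non-decreasing, and it converges by (R1).

\emph{Step 1: reduction to a constant term.} By strong approximation, $\bN(\A)/\bN(\Q)$ has a relatively compact fundamental domain whose finite part is an arbitrarily small open subgroup. For $n$ in such a domain, the finite part of $g_\tau ng_\tau^{-1}$ lies in $K_f$, and the real part tends uniformly to $1$. Since $f$ is uniformly continuous, Lemma \ref{growth} gives
$$
\hat f(g_\tau)=\hat f_\bQ(g_\tau)+o(b(\tau\xi))=\hat f_\bQ(kg_1\exp(-\tau\xi))+o(b(\tau\xi)).
$$
It therefore suffices to prove pointwise convergence of the functions
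$$
\Phi_\tau(g)\coloneqq\hat f_\bQ(g\exp(-\tau\xi))/b(\tau\xi)\qquad\text{on }\bG(\A)/\bL(\Q)\bN(\A).
$$

\emph{Step 2: compactness.} Let $\|g\|$ be the usual adelic norm on $\bG(\A)$. Comparing term by term, $|\hat f(gg')|\ll\|g\|^C\alpha(g')$. So $|\Phi_\tau(g)|\ll\|g\|^C$ uniformly in $\tau$, by Lemma \ref{growth}. Derivatives for the left action commute with the Siegel transform, so they satisfy this bound with the same $C$. Thus every sequence $\tau\to\infty$ has a subsequence along which $\Phi_\tau$ converges locally uniformly. The limit is smooth, left $K_f$-invariant, and of uniform moderate growth. Let $\Phi$ be the difference of two such limits. We must show that $\Phi=0$.

\emph{Step 3: the minimal constant term.} The constant term of $\Phi_\tau$ along $\bP_0$ is \eqref{constant term} at $y=\tau\xi$, divided by $b(\tau\xi)$. The term of \eqref{constant term} indexed by $w$, divided by $b_w(\tau\xi)$, converges. Indeed, this quotient is constant if $w\chi(\xi)=0$. It is eventually zero if $w\chi(\xi)<0$, by \eqref{height below}, and also if $w=1$ and $\chi(\xi)>0$. In the remaining case it converges by Lemma \ref{cells}. The ratios $b_w(\tau\xi)/b(\tau\xi)$ converge as well. Hence $\Phi_{\bP_0}=0$.

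\emph{Step 4: cuspidal components.} Suppose $\Phi\neq0$. Choose a standard $\bQ'=\bL'\bN'\subset\bQ$ which is minimal subject to $\Phi_{\bQ'}\neq0$. By Step 3, $\bQ'\neq\bP_0$. For some $g$, the function $\psi(l)=\Phi_{\bQ'}(gl)$ on $\bL'(\A)^1/\bL'(\Q)$ is non-zero. It is cuspidal by minimality, and has uniform moderate growth. It is therefore rapidly decreasing \cite[I.2.12]{MW95}.

We claim that $\psi$ is orthogonal to $l\mapsto\hat f_{\bQ'}(g'l)$ for every $g'$. Split $X(\Q)$ into the orbits $\bQ'(\Q)wx_0$. The orbit of $wx_0$ contributes $\sum_{q\in\bL'(\Q)/\mathbf R(\Q)}\phi_w(g'lq)$, where $\mathbf R=\bL'\cap w\bP w^{-1}$ is parabolic in $\bL'$ and
$$
\phi_w(g)=\int_{\bN'(\A)/(\bN'\cap w\bP w^{-1})(\A)}f([gnwv_0])\,dn.
$$
The group $\mathbf R(\A)^1$ preserves this measure under conjugation, and multiplies $wv_0$ by ideles of absolute value one. So $\phi_w$ is right $\mathbf R(\A)^1$-invariant. If $\mathbf R\neq\bL'$, we unfold and integrate first over the unipotent radical of $\mathbf R$, and obtain zero. If $\mathbf R=\bL'$, the contribution is constant in $l$. Cuspidal functions are orthogonal to constants, because $\bL'$ has a proper parabolic $\Q$-subgroup. This proves the claim.

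Take $g'=g\exp(-\tau\xi)$, and note that $\exp(-\tau\xi)$ commutes with $\bL'(\A)$. We find that $\psi$ is orthogonal to $l\mapsto(\Phi_\tau)_{\bQ'}(gl)$ for every $\tau$. By dominated convergence it is orthogonal to itself, a contradiction.
\end{proof}

\subsection{The tail of the Siegel transform}
We use the following lemma to handle discontinuous functions.

\begin{lem}\label{averaging}
Let $f\geq0$ be a bounded Borel function supported in a fixed compact subset of $\cC$. For $0\le M_1<M_2$ and $j\in\{0,1\}$,
$$
\int_{\{M_1\le\alpha\le M_2\}}\hat f\alpha^j\,d\mu\ll\|f\|_1\int_{\{M_1/2\le\alpha\le2M_2\}}\alpha^{j+1}\,d\mu.
$$
\end{lem}

\begin{proof}
Let $O$ be a compact neighborhood of $1$ in $G$ whose elements change $\alpha$ by a factor at most $2$. Translate the variable by $g\in O$ and average over $g$. The left side is then $\ll\int_{\{M_1/2\le\alpha\le2M_2\}}\hat f_1\alpha^j\,d\mu$, where $f_1(z)=\int_Of(gz)\,dg$. The function $f_1$ is supported in a fixed compact set. It is $O(\|f\|_1)$, because $g\mapsto gz$ is a submersion. Hence $\hat f_1\ll\|f\|_1\alpha$.
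\end{proof}

\begin{proof}[Proof of Theorem \ref{tail}]
If $p=\infty$ and $w\neq1$, then $\rho-w\rho$ and $w\chi$ both vanish on $\fa_w^+$. By the choice of $s_*$, all $b_w$ are then bounded, and so is $\alpha$.

Let $p<\infty$, and suppose first that $f$ is smooth. Apply \eqref{integration} to $\mathbf 1_{\{\hat f>M\}}$ and insert the partition of unity $\pi_w=b_w^{p+1}/\sum_{w'}b_{w'}^{p+1}$. Since $\hat f(g)\ll b(y)$,
\begin{equation}\label{domination}
\mathbf 1_{\{\hat f(g)>M\}}\,\frac{\pi_w(y)}{\mult(g)}\ll\min\bigl(1,(b_w(y)/M)^{p+1}\bigr).
\end{equation}
Fix $w$. Cut $\fa^+$ along $w\chi=0$ and triangulate the pieces with non-empty interior. On each resulting simplicial cone,
$$
b_w=e^{\ell}\bigl(1+\max(w\chi,0)\bigr)^{\nu_w}
$$
for a linear form $\ell$. By \eqref{index} and the choice of $s_*$, we have $p\ell\le2\rho$ on the cone, with equality exactly at the points of $\mathfrak f_w$. Call an edge \emph{critical} if it lies in $\mathfrak f_w$, and let $j$ be the number of critical edges. If $j=0$, then $b_w^{p+\eps}e^{-2\rho}$ is integrable on the cone for some $\eps\in(0,1)$. The cone then contributes $O(M^{-p-\eps})$.

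Let $j\geq1$. Write $y=y'+\tau\xi$, where $y'$ lies in the cone spanned by the non-critical edges, $\tau>0$, and $\xi$ lies in the open simplex cut out by $\ell=1$ on the cone spanned by the critical edges. Then $dy$ is proportional to $\tau^{j-1}d\tau\,d\xi\,dy'$. Put $\nu'=0$ if $w\chi$ vanishes on the critical edges, and $\nu'=\nu_w$ otherwise. We have $j-1+p\nu'\le\nu$, with equality for some $w\neq1$ and some cone. Substitute
$$
\tau=\log M-\nu'\log\log M+u.
$$
Then
$$
e^{-2\rho(y)}\tau^{j-1}=M^{-p}(\log M)^{j-1+p\nu'}\cdot e^{-pu-2\rho(y')}(\tau/\log M)^{j-1}.
$$

Fix $k,\omega,y',\xi,u$ and let $M\to\infty$. The quotient $b_w(y)/M$ tends to a positive multiple of $e^u$. Each $b_{w'}(y'+\tau\xi)$ is asymptotic to an exponential times a power of $\tau$, so $\pi_w(y)$ and $b(\tau\xi)/b(y)$ converge. By Lemma \ref{rays}, so do $\mult(g)$ and $\hat f(g)/b(y)$. If $\pi_w(y)\to0$, the left side of \eqref{domination} tends to zero. Otherwise $\hat f(g)/M$ tends to a non-negative multiple of $e^u$, and the left side of \eqref{domination} converges for all but at most one $u$.

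After division by $M^{-p}(\log M)^{j-1+p\nu'}$, the whole integrand is
$$
\ll\min\bigl(1,e^{(p+1)(u+\ell(y'))}\bigr)\,e^{-p(u+\ell(y'))}\,e^{-(2\rho-p\ell)(y')}\,(1+|u|+\|y'\|)^C.
$$
This is integrable, since $2\rho-p\ell$ is positive on the non-critical edges. By dominated convergence, $\mathfrak c(f)$ exists. The bound \eqref{domination} also holds with $\alpha$ in place of $\hat f$, so $\mu(\alpha>M)\ll\Delta(M)$.

For the lower bound, take a cone with $j-1+p\nu'=\nu$ and restrict to small $y'$, so that $w\chi(y)\geq-1$. There $\hat f_0(g)\gg b_w(y)$ by Lemma \ref{growth}. The same substitution in \eqref{integration}, together with (R1), gives $\mu(\hat f_0>M)\gg\Delta(M)$. In particular $\mu(\alpha>M)\gg\Delta(M)$. If $f$ has a positive lower bound on an open set, then $f_0$ is bounded by a finite sum of $G$-translates of $f$. Hence $\mu(\hat f>M)\gg\Delta(M)$.

Finally, let $f$ be Riemann integrable. Choose smooth functions $0\le f_-\le f\le f_+$, uniformly bounded and supported in a fixed compact set, such that $f_1=f_+-f_-$ has small integral. Let $0<\eps<1<L$. If $\hat f_1>\eps M$, then $\alpha\gg\eps M$. We discard the set $\{\alpha>LM\}$, and use Markov's inequality and Lemma \ref{averaging} on its complement. This gives
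$$
\limsup_{M\to\infty}\frac{\mu(\hat f_1>\eps M)}{\Delta(M)}\ll L^{-p}+\|f_1\|_1L\eps^{-1-p}.
$$
So all limit points of $\mu(\hat f>M)/\Delta(M)$ lie between $\mathfrak c(f_-)$ and
$$
(1-\eps)^{-p}\mathfrak c(f_-)+O\bigl(L^{-p}+\|f_1\|_1L\eps^{-1-p}\bigr).
$$
Here $\mathfrak c(f_-)\ll_f1$. Choosing first $\eps$ and $L$, and then $f_\pm$, makes this interval arbitrarily short.
\end{proof}

\begin{prop}\label{maximal}
We have $p>1$ if and only if $\bP$ is maximal.
\end{prop}

\begin{proof}
Since $\nu\geq0$, Theorem \ref{tail} shows that $p>1$ if and only if $\E Z<\infty$. Let $\fa_P\subset\fa$ be the Lie algebra of the split center of the Levi subgroup of $\bP$. By unfolding, $\E Z$ is a positive multiple of
$$
\int_\cK\int_{\fa_P}\mathbf 1_{F_1}\bigl(e^{-\chi(y)}[kv_0]\bigr)e^{-2\rho(y)}\,dy\,dk.
$$
This is finite if and only if $\dim\fa_P=1$. (Compare \cite[Theorem A]{Pfi25}.)
\end{proof}

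We put $\varkappa=\E Z$ if $p>1$, and $\varkappa=0$ otherwise.

\section{Approximation of the counting function}\label{approximation}

\subsection{Truncated Siegel transform}
Fix a non-increasing Lipschitz function $\eta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$
\eta_M\coloneqq\eta(\alpha/M),\qquad Z^{(M)}\coloneqq Z\eta_M,\qquad\Theta(M)\coloneqq\E\min(\alpha,M)^2.
$$
By Theorem \ref{tail}, $\Theta(M)$ has order $1$, $(\log M)^{\nu+1}$ or $M^2\Delta(M)$, according as $p>2$, $p=2$ or $p<2$. In all cases
\begin{equation}\label{normalization}
T\Theta(B_T)\asymp B_T^2,\qquad\mu(\alpha>M)\le\Theta(M)/M^2.
\end{equation}
The same theorem gives
\begin{equation}\label{means}
|\E Z^{(M)}-\varkappa|\ll M\Delta(M)\quad(p\neq1),\qquad\E Z^{(M)}\ll(\log M)^{\nu+1}\quad(p=1).
\end{equation}

Choose a Euclidean norm on $\mathfrak g=\operatorname{Lie}(G)$ for which the eigenspaces of $\operatorname{Ad}a_1$ are orthogonal. Let $2\theta\le1$ be a H\"older exponent for $(h,r)$. For a small fixed $\eps_0>0$, define
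$$
\|\varphi\|_*\coloneqq\|\varphi\|_2+\sup_{\xi\in\mathfrak g,\ 0<\|\xi\|\le\eps_0}\|\xi\|^{-\theta}\,\|\varphi\circ\exp\xi-\varphi\|_2.
$$

\begin{prop}\label{covariance}
There is $\delta>0$ such that
\begin{equation}\label{mixing}
|\Cov(\varphi,\psi\circ a_t)|\ll e^{-\delta|t|}\|\varphi\|_*\|\psi\|_*.
\end{equation}
Moreover,
$$
\|Z^{(M)}\|_*^2\ll\Theta(M),\qquad\|\min(\alpha,M)\|_*^2\ll\Theta(M),\qquad\|1-\eta_M\|_*^2\ll\Delta(M).
$$
\end{prop}

\begin{proof}
The group $G$ has no compact factors, $\Gamma$ is a congruence subgroup, and $a_t$ is unbounded in each simple factor. So the flow is exponentially mixing \cite[\S3]{KM99}, \cite{Clo03}: estimate \eqref{mixing} holds with $L^2$-Sobolev norms of some order $l$ in place of $\|\cdot\|_*$. Convolution with a bump function at scale $\eps$ changes $\varphi$ by $O(\eps^\theta\|\varphi\|_*)$ in $L^2$, and the result has Sobolev norm $O(\eps^{-l}\|\varphi\|_2)$. Taking for $\eps$ a small power of $e^{-|t|}$ gives \eqref{mixing}.

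Let $g=\exp\xi$. Since $\log\alpha$ is Lipschitz, $|\eta_M\circ g-\eta_M|\ll\|\xi\|\mathbf 1_{\{M/2\le\alpha\le4M\}}$, and $g$ changes $\min(\alpha,M)$ by a factor $1+O(\|\xi\|)$. This proves the last two bounds.

We also have $|Z\circ g-Z|\le\hat{\mathbf 1}_{D_\eps}\ll\alpha$, with $\eps\ll\|\xi\|^{2\theta}$. Lemma \ref{averaging} gives $\|(Z\circ g-Z)\eta_M\|_2^2\ll\|\xi\|^{2\theta}\Theta(M)$. Together with the estimate for $\eta_M$, this proves the first bound.
\end{proof}

We record two consequences. For every finite set $I\subset\Z$,
\begin{equation}\label{variance}
\Var\Bigl(\sum_{t\in I}Z^{(M)}\circ a_t\Bigr)\ll|I|\,\Theta(M).
\end{equation}
Also, $\mathbf 1_{\{Z>M\}}\le1-\eta_{M/C}$ for a constant $C$, so that
\begin{equation}\label{two events}
\mu(Z>M,\ Z\circ a_t>M')\ll\Delta(M)\Delta(M')+e^{-\delta|t|}\bigl(\Delta(M)+\Delta(M')\bigr).
\end{equation}

\subsection{Effective equidistribution of trajectories}
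Let $\mathfrak p^+$ and $\mathfrak p^-$ be the sums of the eigenspaces of $\operatorname{Ad}a_1$ with eigenvalues $\le1$ and $\geq1$ respectively. Let $P^\pm$ be the corresponding parabolic subgroups. For a continuous function $\varphi$ on $\cX$ put
$$
\|\varphi\|_\pm\coloneqq\|\varphi\|_\infty+\sup_{0\neq\xi\in\mathfrak p^\pm}\|\xi\|^{-1}\|\varphi\circ\exp\xi-\varphi\|_\infty,
$$
and define $\|\varphi\|_{\mathrm{Lip}}$ in the same way using all of $\mathfrak g$. For $t\geq0$,
\begin{equation}\label{no growth}
\|\varphi\circ a_t\|_+\le\|\varphi\|_+,\qquad\|\varphi\circ a_{-t}\|_-\le\|\varphi\|_-.
\end{equation}
The next estimates use Margulis' thickening argument. Estimates of this type are familiar in partially hyperbolic dynamics; see \cite{Dol04}.

\begin{prop}\label{one sided}
There is $\delta>0$ such that for all $t\geq0$,
\begin{equation}\label{past future}
|\E(\varphi\cdot\psi\circ a_t)-\E\varphi\,\E\psi|\ll e^{-\delta t}\|\varphi\|_-\|\psi\|_+,
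\end{equation}
and, for every smooth probability density $\phi$ on $K$,
\begin{equation}\label{K orbit}
\Bigl|\int_K\psi(a_tk\Gamma)\phi(k)\,dk-\E\psi\Bigr|\ll_\phi e^{-\delta t}\|\psi\|_+.
\end{equation}
\end{prop}

\begin{proof}
Fix a smooth probability density $\vartheta$ with small support on the expanded group $U\subset P^-$, and put $\psi'=\int\vartheta(u)\,\psi\circ u\,du$. By invariance of $\mu$,
$$
\E(\varphi\cdot\psi\circ ua_t)=\E\bigl(\varphi\circ(a_{-t}u^{-1}a_t)\cdot\psi\circ a_t\bigr).
$$
So replacing $\psi$ by $\psi'$ in \eqref{past future} costs $O(e^{-\delta t}\|\varphi\|_-\|\psi\|_\infty)$.

For $g=\exp\xi$ near $1$, write $ug=g^+u'$ with $g^+\in P^+$ and $u'\in U$. Then $g^+$ is within $O(\|\xi\|)$ of $1$, and $u\mapsto u'$ is $O(\|\xi\|)$-close to the identity in the $C^1$ sense. Changing variables gives $\|\psi'\|_{\mathrm{Lip}}\ll\|\psi\|_+$. In the same way we replace $\varphi$ by an average $\varphi'$ over the contracted horospherical group, with $\|\varphi'\|_{\mathrm{Lip}}\ll\|\varphi\|_-$. Now \eqref{mixing} gives \eqref{past future}.

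There is a solvable Iwasawa subgroup $R\subset P^+$ for which the product map $R\times K\to G$ is a diffeomorphism. Thicken $\phi\,dk$ on the left by a bump function at scale $\eps$ in $R$. This changes the integral in \eqref{K orbit} by $O(\eps\|\psi\|_+)$. The new measure on $\cX$ has a density of Lipschitz norm $O_\phi(\eps^{-C})$. Apply \eqref{past future} and optimize $\eps$.
\end{proof}

\subsection{Lipschitz approximation of the counting function}

\begin{prop}\label{smoothing}
There are functions $\varphi_t$ on $\cX$, $t\geq1$, such that
$$
\|\varphi_t\|_{\mathrm{Lip}}\ll t^C,\qquad\mu(\varphi_t\neq Z)\ll t^{-2},
$$
and such that, for almost every $k\in K$ and all integers $T\geq1$,
\begin{equation}\label{smooth count}
N_{T,c}(k^{-1}x_0)=\sum_{1\le t<T}\varphi_t(a_tk\Gamma)+O_k(1).
\end{equation}
\end{prop}

\begin{proof}
It suffices to consider large $t$. Let $M$ be a fixed positive power of $t$ with $\mu(\alpha>M/2)\ll t^{-2}$, and put $\eps=t^{-2}M^{-1}$. Since $h$ and $r$ are H\"older, there are functions $f_t,f'_t:\cC\to[0,1]$, with Lipschitz constants $t^{O(1)}$, such that $f_t=\mathbf 1_{F_1}$ outside $D_\eps$ and $\mathbf 1_{D_\eps}\le f_t'\le\mathbf 1_{D_{2\eps}}$. Put
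$$
\varphi_t=\hat f_t\eta_M,\qquad\psi_t=\widehat{f'_t}\,\eta_M+1-\eta_{M/2}.
$$
Both have Lipschitz norm $t^{O(1)}$, and $\E\psi_t\ll\eps M+t^{-2}\ll t^{-2}$ by Lemma \ref{averaging}.

If $\psi_t(g\Gamma)<1$, then $\alpha(g\Gamma)\le M$ and $g\Lambda_0$ misses $D_\eps$, so that $\varphi_t(g\Gamma)=Z(g\Gamma)$. This gives $\mu(\varphi_t\neq Z)\ll t^{-2}$. By \eqref{K orbit} and the Borel--Cantelli lemma, almost every $k$ satisfies $\psi_t(a_tk\Gamma)<1$ for all large $t$. Lemma \ref{comparison} now gives \eqref{smooth count}.
\end{proof}

From now on $t_0=t_0(T)=\lceil(\log T)^2\rceil$.

\begin{prop}\label{transfer}
Let $\Psi_T$ be a function of the variables $\varphi_t\circ a_t$, $t_0\le t\le T$. Suppose that it is bounded and Lipschitz in each variable, uniformly in $T$. Then for every probability density $\phi\in L^1(K)$,
$$
\int_K\Psi_T(k\Gamma)\phi(k)\,dk=\E\Psi_T+o(1).
$$
If $\phi$ is smooth, the error is $O(1/T)$.
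\end{prop}

\begin{proof}
By \eqref{no growth}, $\Psi_T=\psi\circ a_{t_0}$ with $\|\psi\|_+\le T^{O(1)}$. Apply \eqref{K orbit}, and approximate a general $\phi$ in $L^1$.
\end{proof}

\section{Limit laws for the counting function}\label{limit laws}

We first prove the limit laws for $S_T$ with respect to $\mu$, for integers $T$, using Bernstein's method of blocks. Let $n\asymp(\log T)^3$ be a power of $2$. In $\{0,\dots,T-1\}$ we place $J=\lfloor T/(n+t_0)\rfloor$ intervals of length $n$, separated by gaps of length $t_0$. Let $I$ be their union and $I'$ its complement. Then $|I'|=o(T)$.

\begin{lem}\label{blocks}
Let $\zeta=Z$ or $\zeta=Z^{(M)}$, where $M$ may depend on $T$. For fixed $u\in\R$,
$$
\E\exp\Bigl(\frac{iu}{B_T}\sum_{t\in I}\zeta\circ a_t\Bigr)=\Bigl(\E\exp\Bigl(\frac{iu}{B_T}\sum_{t=0}^{n-1}\zeta\circ a_t\Bigr)\Bigr)^J+o(1).
$$
\end{lem}

\begin{proof}
Replacing $\zeta$ by $\varphi_T$, respectively $\varphi_T\eta_M$, changes both sides by $O(1/T)$. We then split off the last block by \eqref{no growth} and \eqref{past future}, with error $T^{O(1)}e^{-\delta t_0}$. We repeat this $J-1$ times.
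\end{proof}

\subsection{The Gaussian case}

\begin{prop}\label{gaussian}
If $p\geq2$, then $(S_T-\varkappa T)/B_T$ converges in distribution to a centered normal law of positive variance.
\end{prop}

\begin{proof}
Here $T\Delta(B_T)\to0$. By Theorem \ref{tail} and \eqref{means}, we may replace $Z-\varkappa$ by $Z^{(B_T)}-\E Z^{(B_T)}$.

Put $M=T^{1/2}(\log T)^{-4}$ and $\zeta=Z^{(B_T)}-Z^{(M)}$. Then
$$
\|\zeta\|_2^2\ll\int_{\{M\le\alpha\le2B_T\}}\alpha^2\,d\mu=o(\Theta(B_T)).
$$
Indeed, the integral tends to zero if $p>2$, and is $O((\log T)^\nu\log\log T)$ if $p=2$. The covariances $\Cov(\zeta,\zeta\circ a_t)$ are therefore both $o(\Theta(B_T))$ and $O(e^{-\delta|t|}\Theta(B_T))$. It follows that $\Var(\sum_{t<T}\zeta\circ a_t)=o(B_T^2)$. So we may replace $Z-\varkappa$ by $Z^{(M)}-\E Z^{(M)}$. By \eqref{variance} we may also omit the times in $I'$.

By Lemma \ref{blocks}, we are left with $J$ independent centered blocks, each bounded by $O(nM)=o(B_T)$. We show below that the limits
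$$
\sigma_t\coloneqq\lim_{T\to\infty}\frac T{B_T^2}\Cov\bigl(Z^{(M)},Z^{(M)}\circ a_t\bigr)
$$
exist. The expressions under the limit are $O(e^{-\delta|t|})$, so the normalized total variance tends to $\sigma^2=\sum_{t\in\Z}\sigma_t$. Lindeberg's theorem then completes the proof, once we know that $\sigma^2>0$.

\emph{Let $p=2$.} The means are bounded and can be ignored. The function $Z+Z\circ a_t$ is a Siegel transform to which Theorem \ref{tail} applies. So $\|\min(Z+Z\circ a_t,M)\|_2^2$ is asymptotic to a positive multiple of $(\log M)^{\nu+1}$. This minimum differs from $Z^{(M)}+Z^{(M)}\circ a_t$ by $O(M)$, and only on a set of measure $O(\Delta(M))$. The squared $L^2$-distance is thus $O((\log M)^\nu)$, which is negligible. By polarization, all $\sigma_t$ exist and $\sigma_0>0$. Since $Z\geq0$, all $\sigma_t$ are non-negative. Hence $\sigma^2>0$.

\emph{Let $p>2$.} Then $Z\in L^2$, $\sigma_t=\Cov(Z,Z\circ a_t)$ and $\Var S_T=\sigma^2T+O(1)$. To show $\sigma^2>0$ we use integrality, as in \cite{AGL01}. Suppose $\sigma^2=0$. Then $S_T-\varkappa T$ is bounded in $L^2$ for all real $T>0$.

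Choose $\tau>0$ with $\varkappa\tau\notin\Z$. The ergodic sums of $S_\tau-\varkappa\tau$ under $a_\tau$ are bounded in $L^2$. Hence $S_\tau-\varkappa\tau=\psi\circ a_\tau-\psi$ for some real $\psi\in L^2$. Since $S_\tau$ is integer-valued, $e^{2\pi i\psi}$ is an eigenfunction of $a_\tau$ with eigenvalue $e^{-2\pi i\varkappa\tau}\neq1$. This contradicts mixing.
\end{proof}

\subsection{The stable case}
We compare long blocks with blocks of fixed length, following an idea of \cite{BJMW11}. A block of fixed length is itself a Siegel transform, so its tail is known.

\begin{prop}\label{stable}
If $p<2$, then $(S_T-A_T)/B_T$ converges in distribution to a non-degenerate $p$-stable law, totally skewed to the right, with $A_T$ as in Theorem \ref{main}.
\end{prop}

\begin{proof}
Let $l$ be a fixed power of $2$. By Theorem \ref{tail}, there is $c_l>0$ such that $T\mu(S_l>sB_T)\to c_ls^{-p}$ for all $s>0$.

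We claim that $c_l\gg l$, uniformly in $l$. As $T\to\infty$, the number of $t\in\{0,\dots,l-1\}$ with $Z\circ a_t>B_T$ has mean $\gg l/T$. By \eqref{two events}, its second moment is $\ll l/T+l^2/T^2$. The Cauchy--Schwarz inequality proves the claim.

By the regular variation of the tail of $S_l$,
\begin{equation}\label{short block}
T\Bigl(\E e^{iuS_l/B_T}-1-\frac{iu}{B_T}\E\min(S_l,B_T)\Bigr)\longrightarrow c_l\,\Xi(u),
\end{equation}
where
$$
\Xi(u)=\int_0^\infty\bigl(e^{ius}-1-iu\min(s,1)\bigr)\,ps^{-p-1}\,ds
$$
is the L\'evy exponent of a $p$-stable law totally skewed to the right.

For real numbers $x_1,\dots,x_m$, telescoping gives
$$
\Bigl|e^{i\sum x_j}-1-\sum_j(e^{ix_j}-1)\Bigr|\le\sum_{j<j'}|e^{ix_j}-1|\,|e^{ix_{j'}}-1|.
$$
We apply this to $x_j=uS_l\circ a_{jl}/B_T$, $0\le j<n/l$. Put $\zeta=\min(1,\alpha/B_T)$. Then $|e^{ix_j}-1|\ll_u\sum_{jl\le t<(j+1)l}\zeta\circ a_t$. By Proposition \ref{covariance} and \eqref{normalization},
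$$
\E(\zeta\cdot\zeta\circ a_t)\ll(\E\zeta)^2+e^{-\delta|t|}/T.
$$
We have $\E\zeta\le T^{-\min(1,1/p)+o(1)}$. Since $p<2$, it follows that $Tn(\E\zeta)^2\to0$. Moreover, the sum of $e^{-\delta|t-t'|}$ over pairs of times in different sub-blocks is $O(n/l)$. Combining these estimates with \eqref{short block}, we get
\begin{equation}\label{long block}
\Xi_T(u)\coloneqq\frac Tn\bigl(\E e^{iuS_n/B_T}-1\bigr)=\frac{iuT}{lB_T}\E\min(S_l,B_T)+\frac{c_l}l\,\Xi(u)+O_u(1/l)+o(1).
\end{equation}
Taking real parts shows that $c_l/l$ is a Cauchy sequence. Its limit $c_\infty$ is positive by the claim.

If $p\neq1$, put $A_T=\varkappa T$. By Karamata's theorem,
$$
\bigl(T\,\E\min(S_l,B_T)-lA_T\bigr)/B_T\longrightarrow c_l/(1-p).
$$
If $p=1$, put $A_T=B_T\operatorname{Im}\Xi_T(1)$. By \eqref{long block} with $l=1$, we then have $A_T=T\,\E\min(Z,B_T)+O(B_T)$. This is asymptotic to a positive multiple of $T(\log T)^{\nu+1}$. In both cases, letting $T\to\infty$ and then $l\to\infty$ in \eqref{long block} gives
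\begin{equation}\label{exponent limit}
\Xi_T(u)-iuA_T/B_T\longrightarrow c_\infty\,\Xi(u)+iuC
\end{equation}
for a real constant $C$.

Put $\vartheta=Jn/T$, which tends to $1$. Since $J|\E e^{iuS_n/B_T}-1|^2\ll_u Tn(\E\zeta)^2\to0$, we have
$$
\bigl(\E e^{iuS_n/B_T}\bigr)^J=\exp\bigl(\vartheta\,\Xi_T(u)+o(1)\bigr).
$$
By Lemma \ref{blocks} and \eqref{exponent limit}, $(\sum_{t\in I}Z\circ a_t-\vartheta A_T)/B_T$ converges to the required law.

Finally, $A_T=T\,\E Z^{(B_T)}+O(B_T)$ in all cases. By \eqref{normalization} and \eqref{variance}, the remainder $(\sum_{t\in I'}Z\circ a_t-(1-\vartheta)A_T)/B_T$ tends to zero in probability.
\end{proof}

\begin{proof}[Proof of the limit laws in Theorem \ref{main}]
Put $S'_T=\sum_{t_0\le t<T}\varphi_t\circ a_t$. By Proposition \ref{smoothing} and the Borel--Cantelli lemma, $S_T-S_T'=O((\log T)^C)$ at $\mu$-almost every point. So Propositions \ref{gaussian} and \ref{stable} hold for $S_T'$.

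Lift the given measure on $X$ to an absolutely continuous measure on $K$, through $k\mapsto k^{-1}x_0$. By Proposition \ref{transfer} applied to $\exp(iuS_T'/B_T)$, the same limit laws hold for $S'_T(k\Gamma)$. By \eqref{smooth count}, this differs from $N_{T,c}(k^{-1}x_0)$ by $O_k((\log T)^C)$. The limit laws follow for integers $T$.

The increments $N_{T+1,c}-N_{T,c}$ are tight, by Propositions \ref{smoothing} and \ref{transfer}. Monotonicity now gives the result for real $T$, where for $p=1$ we put $A_T=A_{\lfloor T\rfloor}$.
\end{proof}

\section{Effective estimate for the counting function}\label{estimate}

\begin{proof}[End of the proof of Theorem \ref{main}]
The first assertion is Proposition \ref{maximal}, and the limit laws have been proved.

\emph{Upper bounds.} Let $T$ be a power of $2$. Let $M$ be the claimed error term, that is, $B_T(\log T)^{3/2+\eps}$ if $p\geq2$ and $B_T(\log T)^{1/p+\eps}$ if $p<2$. Then
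\begin{equation}\label{small probability}
\frac{T\Theta(M)}{M^2}\ll\begin{cases}(\log T)^{-3-2\eps}&\text{if }p\geq2,\\(\log T)^{-1-p\eps}&\text{if }p<2.\end{cases}
\end{equation}
For an integrable function $\zeta$ put
$$
\zeta^\sharp\coloneqq\max_{T'\le T}\Bigl|\sum_{t_0\le t<T'}(\zeta\circ a_t-\E\zeta)\Bigr|.
$$
We claim that, for some $C,\eps'>0$,
\begin{equation}\label{maximal bound}
\mu\bigl((Z^{(M)})^\sharp>CM\bigr)\ll(\log T)^{-1-\eps'}.
\end{equation}

We use the Rademacher--Menshov inequality. It states that if, among $m$ random variables, any $j$ consecutive ones have a sum of second moment at most $jL$, then the largest partial sum in absolute value has second moment $O(mL\log^2 2m)$. For $p\geq2$, this gives \eqref{maximal bound} directly from \eqref{variance} and \eqref{small probability}.

For $p<2$, put $M'=M(\log T)^{-2/(2-p)}$. Then $\Theta(M')\ll\Theta(M)(\log T)^{-2}$, so the same argument applies to $Z^{(M')}$. The difference $\zeta=Z^{(M)}-Z^{(M')}$ is non-negative and satisfies
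$$
\|\zeta\|_*^2\ll\Theta(M),\qquad T\,\E\zeta\ll TM\Delta(M')\ll M(\log T)^{O(1)}.
$$
Cut $[t_0,T)$ into $(\log T)^{O(1)}$ nearly equal intervals, on each of which the sum of the $\zeta\circ a_t$ has mean at most $M$. By positivity, up to an error $M$ it suffices to take the maximum in $\zeta^\sharp$ over their endpoints. The maximal inequality then loses only a factor $(\log\log T)^2$. This proves \eqref{maximal bound}.

By \eqref{means}, $T|\E Z^{(M)}-\varkappa|\ll M$. Also, $\varphi_t\circ a_t=Z^{(M)}\circ a_t$ for all $t_0\le t<T$, outside a set of measure $O(1/t_0+T\Theta(M)/M^2)$. After enlarging $C$ and decreasing $\eps'$, we obtain
$$
\mu\Bigl(\max_{T'\le T}\Bigl|\sum_{t_0\le t<T'}(\varphi_t\circ a_t-\varkappa)\Bigr|>CM\Bigr)\ll(\log T)^{-1-\eps'}.
$$
Apply Proposition \ref{transfer} to a Lipschitz cut-off of this maximum. The same bound follows for the Haar measure on $K$, with $2C$ in place of $C$. It is summable over the powers of $2$. The Borel--Cantelli lemma, \eqref{smooth count} and the monotonicity of $N_{T,c}$ give the upper bounds in (a) and (b).

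\emph{Lower bound for $p\geq2$.} Suppose that the upper limit in (a) is less than some $L$ on a set of positive measure. Apply the limit law to the normalized restriction of the invariant measure to this set. The normal limit would give no mass to $(L,\infty)$, which is impossible.

\emph{Lower bound for $p<2$.} Fix $L\geq1$ and put $M_t=LB_t(\log t)^{1/p}$. The events $\{Z\circ a_t>M_t\}$ have measure $\asymp_L1/(t\log t)$. The sum of these measures over $t_0\le t<T$ tends to infinity. By \eqref{two events} and the Cauchy--Schwarz inequality, their union has measure bounded away from zero.

By Propositions \ref{smoothing} and \ref{transfer}, for every absolutely continuous probability measure on $K$, the set
$$
\{k:\varphi_t(a_tk\Gamma)>M_t/2\text{ for some }t_0\le t<T\}
$$
has measure bounded away from zero as $T\to\infty$. Thus the set of $k$ for which the inequality holds infinitely often has positive mass for every such measure. It is therefore conull. By \eqref{smooth count}, almost every $x$ satisfies $N_{t+1,c}(x)-N_{t,c}(x)>M_t/3$ infinitely often. Since $L$ is arbitrary, (b) follows.

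\emph{Proof of (c).} Here $p\le1$. Suppose that $N_{T,c}\sim a(T)$ on a set of positive measure, and apply the limit law on that set. If $p<1$, then $N_{T,c}/B_T$ has a non-degenerate limit while $N_{T,c}/a(T)\to1$, which is impossible. If $p=1$, then $N_{T,c}/A_T\to1$ in probability. Hence $a(T)\sim A_T\asymp B_T\log T$, which contradicts the lower bound in (b).
\end{proof}

\section{Quadrics and Grassmannians}\label{examples}

\begin{proof}[Proof of Theorem \ref{quadrics}]
Here $\bG$ is the spin group, of relative type $B_r$ or $D_r$. In the usual coordinates,
$$
\chi=y_1,\qquad2\rho=\sum_{i=1}^r(n+2-2i)y_i,
$$
and $w\chi$ runs through the forms $\pm y_j$. If $r=1$ and $w\neq1$, then $\fa_w^+=0$. So $p=\infty$.

Let $r\geq2$. Using the symmetry $y_r\mapsto-y_r$ in type $D_r$, we may work in the cone $y_1\geq\dots\geq y_r\geq0$. If $w\chi=y_j$ with $j\geq2$, the roots in \eqref{sw} are $y_1-y_i$ for $2\le i\le j$. Hence $s_w=j$, $\nu_w=0$, and
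$$
\ell_w=\sum_{i<j}(y_i-y_j)+jy_j=y_1+\dots+y_j.
$$
If $w\chi=-y_j$, the condition $w\chi\geq0$ forces $y_j=\dots=y_r=0$. There $\ell_w=\rho-w\rho=y_1+\dots+y_{j-1}$.

On the edge $(1,\dots,1,0,\dots,0)$ with $i$ ones, we therefore have $\ell_w\le i$ whenever $w\chi\geq0$, while $2\rho=i(n+1-i)$. So the maximum in \eqref{index} is $1/(n+1-r)$. It is attained only for $w\chi=y_r$ and $i=r$, which gives $\nu=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grassmannians}]
Take $\bG=\mathrm{SL}_n$ and $V=\bigwedge^k\R^n$. An element $w\in W^P$ corresponds to a set $I=\{i_1<\dots<i_k\}$, with $w\chi=\sum_{i\in I}y_i$. The roots in \eqref{sw} are $y_a-y_{k+b}$ for $1\le a\le k$ and $1\le b\le i_a-a$. Thus, for $w\neq1$,
\begin{equation}\label{sw grass}
s_w=\max\{k+1+i_a-2a:\ i_a>a\},
\end{equation}
and $\nu_w+1$ is the number of $a$ attaining this maximum.

We evaluate $\ell_w$ at the fundamental coweights $\xi_j$, $1\le j<n$, which span the edges of $\fa^+$. Put
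$$
A=|I\cap[1,j]|,\qquad B=j-A,\qquad C=k-A,\qquad D=n-j-C.
$$
Then
$$
2\rho(\xi_j)=j(n-j),\qquad n\ell_w(\xi_j)=nBC+s_w(AD-BC).
$$
There are three cases.

\emph{Case 1: $AD<BC$.} Then $B,C>0$, and the choice $a=A+1$ in \eqref{sw grass} gives $s_w\geq B+C$. Hence
$$
n\ell_w(\xi_j)\le AB(C+D)+CD(A+B)\le\tfrac14nj(n-j),
$$
so $\ell_w/2\rho\le1/4$ at $\xi_j$.

\emph{Case 2: $AD\geq BC$, and \eqref{sw grass} is attained at some $a>A$.} Since $i_a\le n-k+a$, we have $s_w\le n-A$. Hence
$$
n\ell_w(\xi_j)\le A(n-k)(n-j),
$$
so $\ell_w/2\rho\le(n-k)/n$ at $\xi_j$. Equality holds exactly when $j<k$ and $I=\{1,\dots,j\}\cup\{n-k+j+1,\dots,n\}$.

\emph{Case 3: $AD\geq BC$, and \eqref{sw grass} is attained at some $a\le A$.} Since $a<i_a\le B+a$, we have $B>0$ and $s_w\le n-D$. Hence
$$
n\ell_w(\xi_j)\le Djk,
$$
so $\ell_w/2\rho\le k/n$ at $\xi_j$. Equality holds exactly when $j>k$ and $I=\{j-k+1,\dots,j\}$.

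As $2\le k\le n-2$, both kinds of equality occur, and in both $w\chi(\xi_j)>0$. Therefore $1/p=\max(k,n-k)/n$. In each equality case the set $I$ determines $j$, and a single $a$ attains \eqref{sw grass}. So every non-zero face $\mathfrak f_w$ is a ray with $\nu_w=0$, and $\nu=0$. This proves the theorem for $d=k$.

For $d>k$ the cone $\cC$ is the same, and so is Theorem \ref{tail}. The rest of the proof of Theorem \ref{main} uses only Lemma \ref{coordinates}, the $K$-invariance of $\dist$, and the fact that $a_t$ is a diagonal flow unbounded in each simple factor. Take $x_0=\R^d$ and
$$
a_t=\operatorname{diag}\bigl(e^{-t/k}I_d,\ e^{td/(k(n-d))}I_{n-d}\bigr),\qquad\beta=\frac n{k(n-d)}.
$$
Let $h(z)$ be the norm of the projection of $z$ to $\bigwedge^k\R^d$, and $\cC^\circ=\{h>0\}$. For $z\in\cC^\circ$, the corresponding plane is the graph of a linear map from a $k$-plane of $\R^d$ to $\R^{n-d}$. Let $r(z)$ be the Hilbert--Schmidt norm of this map. Parts (i) and (ii) of Lemma \ref{coordinates} are immediate, with $d_0=k(n-d)$. If $\theta_1,\dots,\theta_k$ are the principal angles with $x_0$, then $r^2=\sum\tan^2\theta_i$ and $h=\|z\|\prod\cos\theta_i$. This gives (iii).
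\end{proof}

\end{document}
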